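\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\trop}{\mathrm{trop}}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Psef}{Psef}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
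\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spin}{Spin}

\title{Cycles and sheaves on powers of an elliptic curve:\\ effective cones, tropicalization, and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve in characteristic zero whose $j$-invariant is not an algebraic integer, for instance a very general one. Using non-Archimedean uniformization, we show that every subvariety of $E^n$ is numerically equivalent to a positive rational combination of abelian subvarieties, and that every coherent sheaf has, up to a multiple, the Chern character of a direct sum of semi-homogeneous sheaves. This determines the effective, pseudoeffective, and nef cones of $E^n$ in all dimensions. In codimension two, the nef cone is the cone of curvature tensors of non-negative sectional curvature. We then prove that deciding whether a class has a multiple represented by an effective cycle, or by a semistable sheaf, is equivalent to Hilbert's tenth problem over $\Q$.
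\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This article is concerned with the numerical classes on an abelian variety that are represented by subvarieties and by coherent sheaves. Gross, Kaur, Ulirsch, and Werner \cite{GKUW} have shown that, on a totally degenerate abelian variety, Mukai's semi-homogeneous bundles \cite{Mukai} tropicalize to linear data on a real torus. The tropicalization of an arbitrary subvariety is only piecewise linear. Our starting point is that, on a power of a Tate curve, every linear piece corresponds to a semi-homogeneous sheaf, and that these sheaves add up to the original class.

Unless stated otherwise, varieties are defined over an algebraically closed field $K$ of characteristic zero. We say that an elliptic curve $E$ is \emph{of Tate type} if $j(E)$ is not an algebraic integer. Over $\CC$ this excludes only countably many curves. A curve over a number field is of Tate type as soon as it has one place of multiplicative reduction. Curves of Tate type have no complex multiplication.

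\subsection*{Effective cycles and abelian subvarieties}

Let $A$ be an abelian variety. Write $N_k(A)$ and $N^k(A)$ for the $\Q$-vector spaces of cycles of dimension and of codimension $k$ modulo numerical equivalence. A class is \emph{effective} if it is a non-negative rational combination of subvarieties. The effective classes form a cone $\Eff_k(A)$. Its closure in $N_k(A)_\R$ is the pseudoeffective cone $\Psef_k(A)$, and its dual is the nef cone $\Nef^k(A)\subseteq N^k(A)_\R$.

For $A=E^n$ with $E$ of Tate type, both $N_k(A)$ and $N^k(A)$ may be identified with the span of the tensors $\xi\otimes\xi$, where $\xi\in\bigwedge^k\Q^n$ is decomposable. We regard these tensors as symmetric operators on $\bigwedge^k\Q^n$ (see Section \ref{sec:classes}).

\begin{maintheorem}[see Theorem \ref{thm:cones}]\label{main:cones}
Let $E$ be an elliptic curve of Tate type and let $0\leq k\leq n$.
\begin{enumerate}[(i)]
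\item On an abelian variety isogenous to $E^n$, every subvariety is numerically equivalent to a positive rational combination of abelian subvarieties.
\item The cone $\Psef_k(E^n)$ consists of the finite sums of tensors $\xi\otimes\xi$ with $\xi\in\bigwedge^k\R^n$ decomposable.
\item A class $\beta\in N^k(E^n)_\R$ is nef if and only if $\langle\beta\xi,\xi\rangle\geq0$ for all decomposable $\xi\in\bigwedge^k\R^n$. In particular, $\Nef^2(E^n)$ is the cone of algebraic curvature tensors on $\R^n$ of non-negative sectional curvature.
\end{enumerate}
\end{maintheorem}

For divisors and curves these statements are classical. The study of the intermediate cones on abelian varieties was initiated by Debarre, Ein, Lazarsfeld, and Voisin \cite{DELV} and continued by Rempel \cite{Rempel}. In \cite{DELV} the pseudoeffective cones are computed for powers of an elliptic curve \emph{with} complex multiplication and for the square of a very general abelian surface. In both cases they coincide with the cones of classes of strongly positive forms.

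Theorem \ref{main:cones} treats the very general elliptic curve, and it describes the effective cone itself as well as its closure. It cannot be obtained from positivity of forms. In Example \ref{ex:cayley} the curvature of the Cayley plane yields an inequality that holds for all surfaces in $E^{16}$ but fails for a strongly positive class. In Section \ref{sec:products} we extend Part (i) to products of powers of elliptic curves with algebraically independent $j$-invariants. Up to isogeny, products of elliptic curves are the only abelian varieties for which it can hold. Curves with integral $j$-invariant and no complex multiplication are out of reach of our method.

The proof expresses the class of a subvariety as a sum over the simplices of a Berkovich skeleton. The closest earlier results are Gubler's formula for canonical measures \cite{Gubler07,Gubler10} and the multiplicity formula of Sturmfels and Tevelev \cite{ST}. Our degree computation is a variant of these. The new point is that on $E^n$ every term of the sum is itself an effective algebraic cycle.

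\subsection*{Coherent sheaves and semi-homogeneous sheaves}

A \emph{semi-homogeneous sheaf} on $A$ is the push-forward of a semi-homogeneous vector bundle on a translate of an abelian subvariety. By Atiyah's classification \cite{Atiyah}, every coherent sheaf on an elliptic curve is an iterated extension of such sheaves. The numerical consequence of this persists on all powers.

\begin{maintheorem}[see Theorem \ref{thm:sheaves}]\label{main:sheaves}
Let $A$ be isogenous to a power of an elliptic curve of Tate type. For every coherent sheaf $\mc F$ on $A$ there are an integer $m\geq1$ and semi-homogeneous sheaves $\mc G_1,\dots,\mc G_s$ such that, modulo numerical equivalence,
\[
\ch\big(\mc F^{\oplus m}\big)=\ch\big(\mc G_1\oplus\cdots\oplus\mc G_s\big)\ .
\]
\end{maintheorem}

In positive rank this is formal. For torsion sheaves it refines Theorem \ref{main:cones} (i), since it also accounts for the lower-order terms of the Chern character.

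\subsection*{The existence problem and rational points}

By Theorem \ref{main:cones} and Tarski's theorem, it is decidable whether a class on $E^n$ is pseudoeffective. Effectivity turns out to be as complicated as an arbitrary Diophantine question over $\Q$.

\begin{maintheorem}[see Theorem \ref{thm:h10} and Corollary \ref{cor:semistable}]\label{main:h10}
Fix an elliptic curve $E$ of Tate type. Each of the following problems can be reduced to the others by an algorithm.
\begin{enumerate}[(i)]
\item Given $n$ and a non-zero class $\alpha\in N_2(E^n)$, decide whether a positive multiple of $\alpha$ is the class of an effective cycle.
\item Given the same data, decide whether a positive multiple of $\alpha$ is the Chern character of a Gieseker-semistable sheaf.
\item Given a system of polynomial equations over $\Q$, decide whether it has a rational solution.
\end{enumerate}
\end{maintheorem}

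Problem (iii) is Hilbert's tenth problem over $\Q$, for which a proof of undecidability appears in the recent preprint \cite{OpenAI}. Granting that result, no algorithm decides whether a cycle class on a projective variety has an effective multiple, even for surfaces in the powers of one elliptic curve over $\Q$. Theorem \ref{main:h10} itself does not depend on \cite{OpenAI}.

The proof passes through a moment problem for measures on $\Q^N$ (for measures on $\Z^N$, compare \cite{Moments}). The difficulty is that the class $\alpha$ has to be written down without knowing a solution of the equations. We overcome it by hiding the solution behind random orthogonal frames, a device inspired by the randomization of matrix products in cryptography \cite{Kilian}.

\section{Numerical classes on powers of an elliptic curve}\label{sec:classes}

In this section $E$ is an elliptic curve without complex multiplication. We translate intersection theory on $E^n$ into multilinear algebra.

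\subsection{Abelian subvarieties}

The homomorphisms $E^k\to E^n$ are given by the integer matrices $\ell\colon\Z^k\to\Z^n$, and we use the same letter for both. If $k=n$, the homomorphism $\ell$ has degree $\det(\ell)^2$. Here and below, a non-dominant morphism has degree zero.

The abelian subvarieties of $E^n$ correspond to the subspaces $P\subseteq\Q^n$, compatibly with inclusions. Write $B_P$ for the abelian subvariety attached to $P$. The cycle $\ell_*[E^k]$ is a positive multiple of $[B_{\ell(\Q^k)}]$ if $\ell$ has rank $k$, and is zero otherwise.

An isogeny induces an isomorphism on numerical classes which respects the effective cones and, up to positive scalars, the classes of abelian subvarieties. Statements about varieties isogenous to $E^n$ therefore reduce to $E^n$.

\subsection{The operator of a cycle}

Equip $\bigwedge^k\Q^n$ with the standard inner product, and view $\xi\otimes\xi$ as the operator $\eta\mapsto\langle\xi,\eta\rangle\xi$.

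\begin{definition}
We denote by $\mc R_k$ the span of the operators $\xi\otimes\xi$ with $\xi\in\bigwedge^k\Q^n$ decomposable. For $\ell\colon\Z^k\to\Z^n$ we write $\xi_\ell$ for the wedge product of the columns of $\ell$. For $\varphi\colon\Z^n\to\Z^k$ we write $\eta_\varphi$ for the wedge product of the rows of $\varphi$.
\end{definition}

\begin{lemma}\label{lem:operator}
\begin{enumerate}[(i)]
\item The $\Q$-algebra $N^*(E^n)$ is generated by the divisor classes $\theta_m=m^*[0]$ for $m\in\Hom(\Z^n,\Z)$, and $\theta_m^2=0$.
\item There is a unique isomorphism $N_k(E^n)\to\mc R_k$, $\alpha\mapsto R_\alpha$, such that
\[
\alpha\cdot\varphi^*[0]=\langle R_\alpha\eta_\varphi,\eta_\varphi\rangle\qquad\text{for all }\varphi\colon\Z^n\to\Z^k\ .
\]
It sends $\ell_*[E^k]$ to $\xi_\ell\otimes\xi_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may assume $K=\CC$. By a theorem of Tate, the Hodge ring of $E^n$ is generated by divisor classes (see \cite[\S4]{vG}). The space $\NS(E^n)_\Q$ consists of the rational symmetric matrices, so it is spanned by the $\theta_m$. These are pulled back from a curve and hence have square zero.

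By (i), the classes $\varphi^*[0]=\theta_{m_1}\cdots\theta_{m_k}$ span $N^k(E^n)$. So $\alpha$ is determined by the function $\varphi\mapsto\alpha\cdot\varphi^*[0]$. Similarly, $R\in\mc R_k$ is determined by the function $\varphi\mapsto\langle R\eta_\varphi,\eta_\varphi\rangle$, because the trace pairing on $\mc R_k$ is positive definite. A product of $n-k$ classes $\theta_m$ is a multiple of the class of an abelian subvariety, so the classes $\ell_*[E^k]$ span $N_k(E^n)$. The Cauchy--Binet formula gives
\[
\ell_*[E^k]\cdot\varphi^*[0]=\det(\varphi\ell)^2=\langle\xi_\ell,\eta_\varphi\rangle^2\ .
\]
Hence the two spaces of functions agree, which proves (ii).
\end{proof}

We identify the dual space $N^k(E^n)$ with $\mc R_k$ by the rule $\beta\cdot\alpha=\tr(\beta R_\alpha)$. The operator of a subvariety $Z$ is determined by the degrees of the maps $\varphi|_Z$, so it does not change under extension of the ground field.

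\section{Skeletons and numerical classes}\label{sec:skeletons}

In this section $\KK$ is the completed algebraic closure of a complete discretely valued field of characteristic zero. All varieties and morphisms are assumed to be defined over a finite extension of that field. Let $E$ be an elliptic curve with $|j(E)|>1$, so that $E^\an=\Gm^\an/q^\Z$ over $\KK$. Normalize the valuation $\nu$ by $\nu(q)=1$. Then $\nu(\KK^*)=\Q$, and taking valuations of coordinates gives maps
\[
\trop\colon(\Gm^n)^\an\longrightarrow\R^n\qquad\text{and}\qquad\trop\colon(E^n)^\an\longrightarrow\R^n/\Z^n
\]
that commute with integer matrices.

\subsection{Semistable skeletons}

Let $Y$ be a smooth projective variety of dimension $k$ with a proper strictly semistable model. The model determines a skeleton $\Sigma\subseteq Y^\an$ and a retraction $\tau\colon Y^\an\to\Sigma$ \cite{Berkovich}. Every stratum of codimension $r$ in the special fibre contributes a simplex
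\[
\Delta=\{w\in\R_{\geq0}^r\mid w_1+\dots+w_r\leq a\},\qquad a\in\Q_{>0},
\]
of volume $\vol(\Delta)=a^r/r!$. Its coordinates are the valuations of local equations of components of the special fibre. We use the following two facts, for which we refer to \cite[\S2]{Gubler07} and \cite[\S5]{Gubler10}.

\begin{enumerate}[(S1)]
\item If $\Delta$ has dimension $k$ and interior $\Delta^\circ$, then $\tau^{-1}(\Delta^\circ)$ is isomorphic to $\trop^{-1}(\Delta^\circ)\subseteq(\Gm^k)^\an$, in such a way that $\tau$ corresponds to $\trop$.
\item For every morphism $f\colon Y\to E^n$ there is a map $f^\trop\colon\Sigma\to\R^n/\Z^n$ with $\trop\circ f^\an=f^\trop\circ\tau$. On each simplex $\Delta$ it lifts to an affine map $w\mapsto\ell_\Delta w+c_\Delta$, where $\ell_\Delta$ is an integer matrix and $c_\Delta\in\Q^n$.
\end{enumerate}

\subsection{The class of a morphism}

\begin{theorem}\label{thm:formula}
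For every morphism $f\colon Y\to E^n$ we have
\[
f_*[Y]=\sum_{\dim\Delta=k}\vol(\Delta)\cdot(\ell_\Delta)_*[E^k]\qquad\text{in }N_k(E^n)\ .
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:operator} it suffices to intersect both sides with the classes $\varphi^*[0]$. Replacing $f$ by $\varphi\circ f$, we may thus assume that $n=k$, and we have to show that
\begin{equation}\label{eq:degree}
\deg f=\sum_{\dim\Delta=k}\vol(\Delta)\cdot\det(\ell_\Delta)^2\ .
\end{equation}

Call $u\in\R^k$, as well as its class $\bar u\in\R^k/\Z^k$, \emph{generic} if $1,u_1,\dots,u_k$ are linearly independent over $\Q$. Over a generic $u$, the non-zero terms of a Laurent polynomial have pairwise distinct valuations. Therefore $\trop^{-1}(u)\subseteq(\Gm^k)^\an$ is a single point. Its completed residue field is the field of Laurent series that converge at $u$, and the monomials form an orthogonal Schauder basis of this field over $\KK$.

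Fix a generic $\bar u$, and let $x\in(E^k)^\an$ be the unique point above it. The value group of its completed residue field $\mc H(x)$ has rational rank $k$ modulo $\Q$. By Abhyankar's inequality, $x$ lies over the generic point of the scheme $E^k$. As the characteristic is zero, it follows that
\begin{equation}\label{eq:local}
\deg f=\sum_{f^\an(y)=x}\big[\mc H(y):\mc H(x)\big]\ ,
\end{equation}
where the sum is empty if $f$ is not dominant.

By (S2), we have $f^\an(y)=x$ if and only if $f^\trop(\tau(y))=\bar u$. The image of a simplex on which $f^\trop$ has rank less than $k$ lies in a rational affine hyperplane, so it contains no generic point. Hence every $w\in\Sigma$ with $f^\trop(w)=\bar u$ is a generic interior point of a $k$-simplex $\Delta$ with $\det\ell_\Delta\neq0$. By (S1) there is exactly one point $y$ with $\tau(y)=w$.

We claim that $[\mc H(y):\mc H(x)]=|\det\ell_\Delta|$. Let $z_1,\dots,z_k$ be the coordinates from (S1). Let $t_1,\dots,t_k$ be the toric coordinates near $x$ that correspond to the lift $u=\ell_\Delta w+c_\Delta$ of $\bar u$. The valuation of an element of $\mc H(y)$ determines its dominant monomial. So, if $\ell_i$ denotes the $i$-th row of $\ell_\Delta$, then
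\[
f^*t_i=\gamma_i\,z^{\ell_i}(1+h_i)\qquad\text{with }\gamma_i\in\KK^*\text{ and }\rho=\max_i|h_i|<1\ .
\]
Let $b$ run through representatives of $\Z^k$ modulo the lattice spanned by the $\ell_i$, and let $m$ run through $\Z^k$. Up to scalars, the elements $z^bf^*(t^m)$ are then the monomials in $z$, each occurring once and multiplied by a factor $1+h$ with $|h|\leq\rho$. Since $\rho<1$, they form another orthogonal Schauder basis of $\mc H(y)$. Thus the $z^b$ are a basis of $\mc H(y)$ over $\mc H(x)$, which proves the claim.

Equation \eqref{eq:local} now reads
\[
\deg f=\sum_{\substack{\dim\Delta=k\\ \det\ell_\Delta\neq0}}|\det\ell_\Delta|\cdot\#\big\{w\in\Delta^\circ\ \big|\ f^\trop(w)=\bar u\big\}\ .
\]
This holds for almost all $\bar u\in\R^k/\Z^k$. The integral over $\bar u$ of the cardinality on the right is $|\det\ell_\Delta|\cdot\vol(\Delta)$, and \eqref{eq:degree} follows.
\end{proof}

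\subsection{The planes of a subvariety}

Let $Z\subseteq E^n$ be a subvariety of dimension $k$. By de Jong's theorem \cite[Theorem 6.5]{deJong}, there is a generically finite surjection $f\colon Y\to Z$ with $Y$ as above. Fix one such $f$ for each $Z$.

\begin{definition}
The \emph{planes} of $Z$ are the subspaces $\ell_\Delta(\Q^k)\subseteq\Q^n$, where $\Delta$ runs through the $k$-simplices for which $\ell_\Delta$ has rank $k$. They form a finite set $\mc P(Z)$.
\end{definition}

\begin{proposition}\label{prop:planes}
\begin{enumerate}[(i)]
\item We have $[Z]=\sum_{P\in\mc P(Z)}c_P[B_P]$ with all $c_P\in\Q_{>0}$.
\item If $W\subseteq Z$ is a subvariety, then every plane of $W$ is contained in a plane of $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is Theorem \ref{thm:formula}, divided by the degree of $Y$ over $Z$.

The set $Z^\trop=\trop(Z^\an)$ equals $f^\trop(\Sigma)$. By \cite[Theorem 1.1 and \S6]{Gubler07} it is a finite union of polytopes of dimension exactly $k$. The images of the simplices on which $f^\trop$ has smaller rank are therefore nowhere dense in $Z^\trop$. The remaining images are closed, so they cover $Z^\trop$. Hence the preimage of $Z^\trop$ in $\R^n$ is a countable union of polytopes, each parallel to a plane of $Z$.

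Let $P'\in\mc P(W)$. Since $W^\trop\subseteq Z^\trop$, this union contains a polytope $\sigma$ that spans a translate of $P'_\R$. One of the countably many polytopes meets $\sigma$ in a set of positive measure in $\sigma$, and the corresponding plane of $Z$ contains $P'$.
\end{proof}

\begin{remark}\label{rem:transfer}
Proposition \ref{prop:planes} applies to any finite collection of subvarieties of $E^n$, where $E$ is a curve of Tate type over an arbitrary $K$. Indeed, these data are defined over a finitely generated subfield $K_1\subseteq K$. The field $\Q(j(E))$ has a discrete valuation with $\nu(j(E))<0$, namely a $p$-adic one if $j(E)$ is algebraic and the one at infinity otherwise. It extends to a discrete valuation of $K_1$, through a Gauss extension followed by a finite extension. We take for $\KK$ the completed algebraic closure of the completion of $K_1$. By Lemma \ref{lem:operator}, the relations in Proposition \ref{prop:planes} (i) then also hold over $K$.
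\end{remark}

\section{Cones of cycles}\label{sec:cones}

From now on $E$ is an elliptic curve of Tate type over $K$.

\subsection{Effective and nef classes}

\begin{theorem}\label{thm:cones}
Let $A$ be isogenous to $E^n$. Then $\Eff_k(A)$ is generated over $\Q_{\geq0}$ by the classes of abelian subvarieties. Moreover, with $\xi$ and $\xi_i$ denoting decomposable elements of $\bigwedge^k\R^n$, we have
\[
\Psef_k(E^n)=\Big\{\sum\nolimits_i\xi_i\otimes\xi_i\Big\}\qquad\text{and}\qquad\Nef^k(E^n)=\big\{\beta\ \big|\ \langle\beta\xi,\xi\rangle\geq0\text{ for all }\xi\big\}\ .
\]
For $k=2$, the latter is the cone of algebraic curvature tensors of non-negative sectional curvature.
\end{theorem}

\begin{proof}
The first statement follows from Proposition \ref{prop:planes} (i) and Remark \ref{rem:transfer}. The operators $\xi\otimes\xi$ with $|\xi|=1$ have trace one and form a compact set, so they generate a closed cone. Rational subspaces are dense in the real Grassmannian, so this cone is $\Psef_k(E^n)$. The description of the nef cone follows by duality.

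For $k=2$, the orthogonal complement of $\mc R_2$ among symmetric operators is the space $\bigwedge^4\Q^n$ of Pl\"ucker quadrics. So $\mc R_2$ is cut out by the first Bianchi identity. For a decomposable unit vector $\xi$, the number $\langle\beta\xi,\xi\rangle$ is by definition the sectional curvature of $\beta$ at $\xi$.
\end{proof}

Results on curvature tensors thus become results on cycles. For instance, by \cite{BKM} the cone $\Nef^2(E^n)$ is not a linear image of a spectrahedron when $n\geq5$.

\begin{example}\label{ex:cayley}
Let $K=\CC$ and $n=16$. Under $\Spin(9)$ we have
\[
\textstyle\bigwedge^2\R^{16}=\mathfrak{spin}(9)\oplus\bigwedge^3\R^9\ ,
\]
with absolutely irreducible summands of dimensions $36$ and $84$ (see \cite{Friedrich}). The curvature operator $R$ of the Cayley plane $F_4/\Spin(9)$ is a positive multiple of the projection onto the first summand. In the usual normalization its sectional curvatures lie in $[1,4]$ (see \cite[Chapter 3]{Besse}). So $R-1$ is nef. The projection $\Pi$ onto the second summand is a linear combination of $1$ and $R$, and hence defines a class in $N_2(E^{16})_\R$. This class is not pseudoeffective, since $\tr((R-1)\Pi)=-84$.

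On the other hand, the strongly positive classes on a complex torus $\CC^n/\Lambda$ correspond to the sums of Hermitian operators $\xi\otimes\bar\xi$ with $\xi\in\bigwedge^2\CC^n$ decomposable. Let $\xi$ be the wedge product of the weight vectors of $\CC^{16}$ of weights $(\frac12,\frac12,\frac12,\pm\frac12)$. Its weight $(1,1,1,0)$ is not a root of $\mathfrak{spin}(9)$, so $\xi$ lies in the second summand. By Schur's lemma, the average of $\xi\otimes\bar\xi$ over $\Spin(9)$ is a positive multiple of $\Pi$. So $\Pi$ is strongly positive. By \cite[Theorem A]{DELV}, it becomes pseudoeffective whenever $E$ is deformed to a curve with complex multiplication.
\end{example}

\subsection{Products}\label{sec:products}

If the effective curve classes on an abelian variety $A$ are generated by elliptic curves, then $A$ is isogenous to a product of elliptic curves. Indeed, the elliptic curves that occur in the class of a complete intersection curve must generate $A$. For very general products the converse holds, in all dimensions.

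\begin{theorem}
Let $X$ be a smooth projective variety defined over an algebraically closed subfield $K_0\subseteq K$, and suppose that $j(E)$ is transcendental over $K_0$. Then $\Eff_k(E^n\times X)$ is generated by products of an abelian subvariety of $E^n$ and a subvariety of $X$. In particular, if $j(E_1),\dots,j(E_s)$ are algebraically independent, the effective cones of $E_1^{n_1}\times\dots\times E_s^{n_s}$ are generated by abelian subvarieties.
\end{theorem}

\begin{proof}
The \'etale cohomology class of a cycle on $E^n\times X$ is fixed by the absolute Galois group of a finitely generated extension of $K_0(j(E))$. This group acts trivially on $H^*(X)$, and it acts on $H^1(E)$ with Zariski dense image in $\mathrm{SL}_2$. The $\mathrm{SL}_2$-invariants in $H^*(E^n)$ are spanned by $N^*(E^n)$. Pairing with a basis of $N^*(E^n)$, we conclude that $N^*(E^n\times X)=N^*(E^n)\otimes N^*(X)$.

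Given a subvariety of $E^n\times X$, choose the valuation in Remark \ref{rem:transfer} to be trivial on $K_0$. By de Jong's theorem, the subvariety is the generically finite image of a morphism $(f,h)\colon Y\to E^n\times X$ such that $h$ extends to a strictly semistable model of $Y$. For any such morphism with $\dim Y=k$ we claim that
\[
(f,h)_*[Y]=\sum_S\vol(\Delta_S)\cdot(\ell_{\Delta_S})_*\big[E^{\dim\Delta_S}\big]\times h_*[S]\ ,
\]
where $S$ runs through the closed strata of the special fibre and $\Delta_S$ is the simplex of $S$. This implies the first statement, because the cycles $h_*[S]$ specialize to effective cycles over $K_0$.

It suffices to intersect both sides with $\varphi^*[0]\times\gamma$, where $\varphi\colon\Z^n\to\Z^r$ and $\gamma\in N^{k-r}(X)$. Suppose first that $\gamma$ is a product of very ample divisors. By Bertini's theorem, applied on all strata, the preimages of general members cut out a strictly semistable model of relative dimension $r$. For each $S$ with $\dim\Delta_S=r$, its skeleton contains $h_*[S]\cdot\gamma$ copies of $\Delta_S$, on which $f^\trop$ is the same affine map. These are all its $r$-simplices. So the required equality is Theorem \ref{thm:formula}.

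In general, $N^*(X)$ is spanned by components of Chern characters of vector bundles. Each of these is the push-forward of a polynomial in very ample divisors on a flag bundle $X'\to X$. Replacing $X$ by $X'$ and $Y$ by $Y\times_XX'$ changes neither the simplices nor the affine maps, so we are reduced to the first case. The last statement of the theorem follows by induction on $s$.
\end{proof}

\section{Semi-homogeneous sheaves}\label{sec:sheaves}

In this section we pass from cycles to sheaves. By \cite{Mukai}, for every abelian variety $B$ and every $H\in\NS(B)_\Q$ there is a semi-homogeneous vector bundle of slope $H$. Its Chern character is a positive multiple of $e^H$.

\subsection{Chern characters}

\begin{lemma}\label{lem:positive rank}
Every class in $N^*(E^k)$ with positive component in degree zero is a positive rational combination of classes $e^H$ with $H\in\NS(E^k)_\Q$.
\end{lemma}

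\begin{proof}
Let $C$ be the set of rational convex combinations of the $e^H$. It is closed under products, and it contains $e^{t\theta_m}=1+t\theta_m$ for all $t\in\Q$. If it contains $1\pm\gamma$, then it contains
\[
1+t\gamma\theta_m=\tfrac12(1+\gamma)(1+t\theta_m)+\tfrac12(1-\gamma)(1-t\theta_m)\ .
\]
By induction, $C$ contains $1+t\theta_{m_1}\cdots\theta_{m_j}$ for all $t\in\Q$ and $j\geq1$. By convexity and Lemma \ref{lem:operator} (i), it contains $1+N^{>0}(E^k)$.
\end{proof}

\begin{theorem}\label{thm:sheaves}
Let $\mc F$ be a coherent sheaf on an abelian variety $A$ isogenous to $E^n$. Then a positive multiple of $\ch(\mc F)\in N^*(A)$ is the Chern character of a direct sum of semi-homogeneous sheaves.
\end{theorem}

\begin{proof}
The inclusion $i\colon B\to A$ of an abelian subvariety has trivial normal bundle, so $\ch$ commutes with $i_*$. We therefore have to write $\ch(\mc F)$ as a positive rational combination of classes $i_*e^H$. This problem is invariant under isogeny, so let $A=E^n$.

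Let $Z_1,\dots,Z_s$ be the irreducible components of the support of $\mc F$. The Todd class of $A$ is trivial. So the Riemann--Roch theorem for singular schemes \cite[Theorem 18.3]{Fulton} gives
\[
\ch(\mc F)=\sum_ir_i[Z_i]+\sum_ja_j[W_j]\ ,
\]
where $r_i>0$ is the length of $\mc F$ at the generic point of $Z_i$, the $a_j$ are rational, and each $W_j$ is a proper subvariety of some $Z_i$. Apply Proposition \ref{prop:planes} (i) to all of these subvarieties. By Proposition \ref{prop:planes} (ii), each plane of each $W_j$ is properly contained in a plane of some $Z_i$. Collecting terms, we obtain
\[
\ch(\mc F)=\sum_{P\in\mc P(Z_1)\cup\dots\cup\mc P(Z_s)}(i_P)_*(c_P+\beta_P)
\]
with $c_P>0$ and $\beta_P\in N^{>0}(B_P)$, where $i_P\colon B_P\to A$ is the inclusion. Now apply Lemma \ref{lem:positive rank} on each $B_P\cong E^{\dim P}$.
\end{proof}

\subsection{Moduli spaces}

\begin{corollary}\label{cor:semistable}
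Fix a polarization on $E^n$. For a non-zero class $\alpha\in N_k(E^n)$ the following are equivalent.
\begin{enumerate}[(i)]
\item The class $\alpha$ is effective.
\item A positive multiple of $\alpha$ is the Chern character of a Gieseker-semistable sheaf.
\end{enumerate}
\end{corollary}

\begin{proof}
The top-dimensional term of the Chern character of a non-zero sheaf is a non-zero effective class, so (ii) implies (i). Conversely, by Theorem \ref{thm:cones} we can write $m\alpha=\sum_i[B_i]$ with $m\geq1$ and abelian subvarieties $B_i$. The sheaf $\mc O_{B_i}$ is stable, has Chern character $[B_i]$, and has reduced Hilbert polynomial $t^k/k!$. So $\bigoplus_i\mc O_{B_i}$ is semistable.
\end{proof}

\begin{remark}
Theorem \ref{thm:cones} also determines the effective cones of the moduli spaces $M_{H,s}(E^n)$ of semi-homogeneous bundles studied in \cite{GKUW}. By \cite[Theorem A]{GKUW}, such a space is the $s$-th symmetric power of an abelian variety isogenous to $E^n$. It thus receives a finite surjection from $E^{ns}$, and its effective cones are generated by the images of abelian subvarieties.
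\end{remark}

\section{Effectivity and rational points}\label{sec:h10}

In this section we prove Theorem \ref{main:h10}. A class $\alpha$ is given to an algorithm as the rational matrix $R_\alpha$. There are three steps: we relate effectivity to sums of fourth powers, we bring Diophantine equations into a normal form, and we attach a tensor to each normal form.

\subsection{Sums of fourth powers}

Identify $\Q^N\otimes\Q^N$ with a summand of $\bigwedge^2(\Q^N\oplus\Q^N)$ via $x\otimes y\mapsto(x,0)\wedge(0,y)$. A symmetric tensor $T\in(\Q^N)^{\otimes4}$ is then an operator on $\bigwedge^2\Q^{2N}$ whose image consists of symmetric matrices. It is a linear combination of tensors $x^{\otimes4}=(x\otimes x)\otimes(x\otimes x)$, so it lies in $\mc R_2$. Let $\alpha_T\in N_2(E^{2N})$ be the corresponding class.

\begin{lemma}\label{lem:fourth powers}
The class $\alpha_T$ is effective if and only if $T=\sum_ic_ix_i^{\otimes4}$ with $c_i\in\Q_{>0}$ and $x_i\in\Q^N$.
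\end{lemma}

\begin{proof}
The condition is clearly sufficient. If $\alpha_T$ is effective, then Theorem \ref{thm:cones} gives $T=\sum c_i\,\xi_i\otimes\xi_i$ with $c_i\in\Q_{>0}$ and non-zero rational decomposable $\xi_i$. The summands are positive semidefinite, so every $\xi_i$ lies in the image of $T$ and is a symmetric matrix. A non-zero matrix is decomposable as a bivector only if it has rank one. So $\xi_i$ is a rational multiple of some $x_i\otimes x_i$ with $x_i\in\Q^N$.
\end{proof}

\begin{example}
The tensor $T=(1,\sqrt2)^{\otimes4}+(1,-\sqrt2)^{\otimes4}$ is rational, and $\alpha_T\in N_2(E^4)$ is pseudoeffective. But $T$ is annihilated by the quartic $(2x_1^2-x_2^2)^2$, which is positive on $\Q^2\setminus\{0\}$. So $\alpha_T$ is not effective.
\end{example}

\subsection{A normal form for Diophantine equations}

We write $|x|$ for the Euclidean norm. We repeatedly use that every non-negative rational number is a sum of four rational squares.

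\begin{lemma}\label{lem:normal form}
From a system of polynomial equations over $\Q$ one can compute orthogonal projections $P_1,\dots,P_m$ of some $\Q^d$ and rational numbers $c_0,\dots,c_m$ such that the system has a rational solution if and only if
\begin{equation}\label{eq:normal form}
|x|^2=c_0,\qquad|P_jx|^2=c_j\quad(1\leq j\leq m)
\end{equation}
has a solution $x\in\Q^d$.
\end{lemma}

\begin{proof}
After introducing unknowns for products, we may assume that the equations have degree at most two in $y_1,\dots,y_s$. Following R.~M.~Robinson (see \cite[\S II.7]{Smorynski}), homogenize them to quadratic forms with a variable $y_0$, and add the equations
\[
u^2-2v^2=y_0^2\qquad\text{and}\qquad u^2=y_1^2+\dots+y_s^2+t_1^2+\dots+t_4^2\ .
\]
A rational solution with $y_0=0$ is trivial. Every solution of the original system extends to a solution with $y_0=1$, since Pell's equation has arbitrarily large solutions. So we are reduced to deciding whether quadratic forms $f_1,\dots,f_r$ have a common rational zero $y\neq0$. By rescaling, we may ask instead for a zero with $1\leq|y|^2\leq4$.

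Write $f_i=g_i-h_i$, where $g_i$ and $h_i$ are sums of squares of rational linear forms. Choose an integer $M$ that bounds all $g_i$ on the ball $|y|^2\leq4$. Our problem is equivalent to the solvability of
\[
g_i(y)+|z_i|^2=M,\qquad h_i(y)+|z_i|^2=M,\qquad|y|^2+|z'|^2=4,\qquad|z'|^2+|z''|^2=3\ ,
\]
with new unknowns $z_i,z',z''\in\Q^4$. Introduce one more unknown for each occurrence of a linear form in some $g_i$ or $h_i$, together with the homogeneous linear equation defining it. Let $x$ be the vector of all unknowns. Each displayed equation now reads $|Px|^2=c$ for a coordinate projection $P$. Each linear equation reads $|Px|^2=0$ for the projection $P$ onto a rational line. Finally, on the set of solutions $|x|^2$ is bounded by a computable integer $c_0$, so four further unknowns allow us to impose $|x|^2=c_0$.
\end{proof}

\subsection{Hiding the solution}

Fix a system \eqref{eq:normal form}. We enlarge it in such a way that no four unknowns reveal anything about $x$.

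Consider the grid with vertex set $\{0,\dots,4m\}\times\{0,\dots,4\}$ and edges $e=(v,w)$ directed to the right and upwards. Row $0$ is the \emph{bottom row} and row $4$ is the \emph{top row}. The columns $4j$ with $1\leq j\leq m$ are called \emph{marked}. Our unknowns are
\begin{itemize}
\item a $d\times d$ matrix $U_e$ for every edge $e$,
\item a $d\times d$ matrix $C_v$ for every vertex $v$ in a marked column,
\item a vector $X_v$ for every vertex $v$ in the top row, and a vector $Y_v$ for every $v=(4j,4)$ with $1\leq j\leq m$.
\end{itemize}
We impose the following equations, all of degree at most two.
\begin{enumerate}[(a)]
\item Every $U_e$ is orthogonal, and $U_e=1$ in the bottom row. For each unit square, the products of the $U_e$ along the two directed paths around it agree.
\item We have $C_{(4j,0)}=P_j$, and $C_wU_e=U_eC_v$ for every edge $e=(v,w)$ in a marked column.
\item In the top row we have $|X_v|^2=c_0$ for every vertex $v$ and $X_w=U_eX_v$ for every edge $e=(v,w)$. For $v=(4j,4)$ we have $Y_v=C_vX_v$ and $|Y_v|^2=c_j$.
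\end{enumerate}

Let $G$ be the group of families $a=(a_v)$ of orthogonal $d\times d$ matrices, indexed by the vertices, with $a_v=1$ in the bottom row. The grid with its squares filled in is simply connected, so (a) says that $U_e=a_wa_v^{-1}$ for a unique $a\in G$. It follows that, over $\Q$ as well as over $\R$, the solutions of (a)--(c) are exactly
\[
U_e=a_wa_v^{-1},\qquad C_v=a_vP_ja_v^{-1},\qquad X_v=a_vx,\qquad Y_v=a_vP_jx\ ,
\]
where $a\in G$ and $x$ solves \eqref{eq:normal form}. In the formulas for $C_v$ and $Y_v$, the vertex $v$ lies in column $4j$.

Let $\Phi(a,x)\in\R^N$ be the vector of all these entries, preceded by a coordinate equal to $1$. For a real solution $x$ of \eqref{eq:normal form} define
\[
T(x)=\int_{G(\R)}\Phi(a,x)^{\otimes4}\,da\ ,
\]
where $da$ is the Haar probability measure. The integral of a polynomial with rational coefficients over a product of orthogonal groups is a computable rational number (see \cite{CS}).

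\begin{proposition}\label{prop:hiding}
The tensor $T=T(x)$ does not depend on the real solution $x$.
\end{proposition}

\begin{proof}
Let $x$ and $x'$ be real solutions. For each $j$ we have $|P_jx|=|P_jx'|$ and $|(1-P_j)x|=|(1-P_j)x'|$. So there is an orthogonal matrix $\gamma_j$ that commutes with $P_j$ and satisfies $\gamma_jx=x'$.

An entry of $\Phi^{\otimes4}$ is a product of at most four entries of the unknowns. Let $\Gamma$ be the subgraph formed by the vertices and the edges (with their endpoints) that index these factors. Let $\Gamma_0$ be a connected component of $\Gamma$ that contains the vertex of a factor of type $X$ or $Y$. Then $\Gamma_0$ meets the top row and has at most three edges. Hence it avoids the bottom row and meets at most one marked column. If it meets column $4j$, put $\gamma=\gamma_j$; otherwise put $\gamma=\gamma_1$.

Replace $a_v$ by $a_v\gamma$ at all vertices of $\Gamma_0$, and do the same for every such component. This substitution preserves the Haar measure. It leaves the factors of type $U$ unchanged. It also leaves the factors of type $C$ unchanged, since $\gamma_j$ commutes with $P_j$. It turns $a_vx$ into $a_vx'$ and $a_vP_jx$ into $a_vP_jx'$. So the given entry has the same integral for $x$ and for $x'$.
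\end{proof}

\begin{proposition}\label{prop:encoding}
Suppose that \eqref{eq:normal form} has a real solution. Then it has a rational solution if and only if $T$ is rational and $\alpha_T$ is effective.
\end{proposition}

\begin{proof}
Let $x$ be a rational solution. Then $\Psi(a)=\Phi(a,x)^{\otimes4}$ is a polynomial map with rational coefficients, so $T=T(x)$ is rational. As the barycentre of a measure with support $\Psi(G(\R))$, the tensor $T$ lies in the relative interior of the convex hull of this compact set. The subgroup $G(\Q)$ is dense in $G(\R)$, because orthogonal groups are generated by reflections. So the convex hull of $\Psi(G(\Q))$ has the same relative interior. Hence $T$ is a convex combination of finitely many $\Psi(a)$ with $a\in G(\Q)$. All these tensors are rational, so the coefficients may be chosen rational. By Lemma \ref{lem:fourth powers}, the class $\alpha_T$ is effective.

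Conversely, let $\alpha_T$ be effective, and write $T=\sum b_iw_i^{\otimes4}$ with $b_i>0$ and $w_i\in\Q^N$. Homogenize any one of the equations (a)--(c) to a quadratic form $f$, using the leading coordinate. The quartic $f^2$ is a linear functional on symmetric $4$-tensors. It vanishes on all $\Phi(a,x)^{\otimes4}$, and hence on $T$. Thus $\sum b_if(w_i)^2=0$, and every $w_i$ satisfies all homogenized equations. The fourth power of the leading coordinate takes the value $1$ on $T$, so some $w_i$ has a non-zero leading coordinate. After rescaling, this $w_i$ is a rational solution of (a)--(c), and it yields a rational solution of \eqref{eq:normal form}.
\end{proof}

\begin{theorem}\label{thm:h10}
\begin{enumerate}[(i)]
\item From a class $\alpha\in N_k(E^n)$ one can compute a system of polynomial equations over $\Q$ that has a rational solution if and only if $\alpha$ is effective.
\item From a system of polynomial equations over $\Q$ one can compute an integer $n$ and a non-zero class $\alpha\in N_2(E^n)$ that is effective if and only if the system has a rational solution.
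\end{enumerate}
\end{theorem}

\begin{proof}
Let $D=\dim\mc R_k$. By Theorem \ref{thm:cones} and Carath\'eodory's theorem, $\alpha$ is effective if and only if
\[
R_\alpha=\sum_{i=1}^Dc_i\,\xi_i\otimes\xi_i\ ,
\]
where each $c_i$ is a sum of four rational squares and each $\xi_i$ is a wedge product of $k$ rational vectors. This is the system required in (i).

For (ii), first compute the normal form \eqref{eq:normal form} by Lemma \ref{lem:normal form}. By quantifier elimination over $\R$, decide whether it has a real solution. If it does, find a solution $x$ with real algebraic coordinates, and compute the real algebraic entries of $T(x)$. If there is no real solution, or if an entry is irrational, output the non-effective class $-[E^2]\in N_2(E^2)$. Otherwise output $\alpha_{T(x)}\in N_2(E^{2N})$, which is non-zero because one entry of $T(x)$ equals $1$. By Propositions \ref{prop:hiding} and \ref{prop:encoding}, the output is effective precisely when the system has a rational solution.
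\end{proof}

\end{document}
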